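\documentclass[letterpaper,11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\usepackage[nameinlink,noabbrev]{cleveref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb F}
\newcommand{\U}{\mathbf U}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\KL}{D_{\mathrm{KL}}}
\DeclareMathOperator{\Ov}{Ov}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\err}{err}

\title{An Inverse-Ackermann Threshold for Polynomial Sources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A degree-$d$ polynomial source is obtained by feeding any number of uniform
bits to $N$ polynomials of degree at most $d$ over $\F_2$. Let $c_d$ be the
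largest constant such that every such source has overlap at most
$\exp(-c_dN)$ with $\Ber(1/3)^{\otimes N}$. Zhong recently proved that
$c_d\geq\delta_d^6>0$, where $\delta_d$ is the distance from $1/3$ to the
acceptance probabilities of degree-$d$ polynomials. That argument does not say
how large $\delta_d$ is, or for which growing degrees the lower bound survives.

We answer both questions. Let $A_k$ be the $k$th function of the Ackermann
hierarchy. For every $d\geq4$,
\[
 A_{d-1}(3)\leq 1/c_d\leq A_{d-1}(19).
\]
Consequently there is a sharp threshold at the inverse Ackermann function
$\alpha(N)$. For all large $N$, every source of degree $\alpha(N)$ has overlap at
most $\exp(-N/\log^*N)$ with $\Ber(1/3)^{\otimes N}$, while some source of degree
$\alpha(N)+2$ is within statistical distance $2^{-N}$ of it. For coordinates
that are functions of $r$ polynomials of degree $d\geq3$, the optimal exponent
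is $1/A_d(\Theta(r))$. We also improve Zhong's amplification to
$c_d\geq3\delta_d^4$ in every degree.

The lower bounds rest on a short proof of the Kaufman--Lovett theorem over
$\F_2$ with a polylogarithmic bound: a degree-$d$ polynomial with bias at least
$2^{-k}$ is a function of $(2^{d+1}(k+3))^{d-1}$ polynomials of lower degree.
\end{abstract}

\tableofcontents

\section{Introduction}

The complexity of a distribution is measured by the resources needed to generate
it from uniform random bits~\cite{Viola12}. We study the resource of algebraic
degree. A \emph{degree-$d$ polynomial source} on $N$ bits is the law $Q(\U_s)$ of
a map $Q:\F_2^s\to\F_2^N$ whose coordinates have degree at most $d$, applied to a
uniform seed of any length $s$. We compare it with a target $M$ through the
\emph{overlap}
\[
 \Ov(P,M)=\sum_y\min\{P(y),M(y)\},
\]
which is one minus the statistical distance. Our main target is
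$\Ber(1/3)^{\otimes N}$.

\paragraph{From one coordinate to many.}
Even a single coin of bias $1/3$ is out of reach in bounded degree. The
\emph{gap}
\[
 \delta_d=\inf\bigl\{\,|\Pr[q(\U_s)=1]-1/3| : s\geq0,\ \deg q\leq d\,\bigr\}
\]
is positive for every $d$. Lovett~\cite{Lovett09} proved this in the language of
Reed--Muller weights. Khodabandeh and Shinkar~\cite{KS26} also proved it, and
went on to show that constant-degree sources have overlap $o(1)$ with
$\Ber(1/3)^{\otimes N}$. They conjectured that the overlap is exponentially
small, and Zhong~\cite[Theorem~4]{Zhong26} confirmed this. If $c_d$ denotes the
largest constant for which
\[
 \Ov\bigl(X,\Ber(1/3)^{\otimes N}\bigr)\leq e^{-c_dN}
\]
holds for all $N$ and all degree-$d$ sources $X$, then Zhong's theorem states
that $c_d\geq\delta_d^6$.

\paragraph{The dependence on the degree.}
This settles the dependence on $N$ and leaves the dependence on $d$ open. For
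samplers in which each output reads $\ell$ seed bits, the gap is $2^{-\ell}/3$
and the exponent is at least $2^{-O(\ell^2)}$~\cite{KOW24}. For polynomials of
general degree, the known proofs that $\delta_d>0$ combine regularization with
the bias-versus-rank theorem of Kaufman and Lovett~\cite{KL08}, and both steps
have Ackermann-type bounds. In the other direction, truncating the binary
expansion of $1/3$ gives an accurate sampler of degree $O(\log N)$. It is natural
to suspect that the enormous constants come from the method. We show that they
belong to the problem.

\subsection{Our Results}

Let $A_1(n)=2n$, and let $A_{k+1}(n)$ be the result of applying $A_k$ to the
number $1$ a total of $n$ times. Thus $A_2(n)=2^n$, and $A_3(n)$ is a tower of $n$
twos. Our main result locates $c_d$ in this hierarchy, up to the value of a
constant argument: for every $d\geq4$,
\begin{equation}
 \frac1{A_{d-1}(19)}\leq c_d\leq\frac1{A_{d-1}(3)}
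 \label{eq:intro-main}
\end{equation}
(\Cref{thm:main}). The seed length is unrestricted. The same theorem treats
coordinates that are arbitrary Boolean functions of $r$ polynomials of degree
$d\geq3$, where the optimal exponent lies between $1/A_d(26r)$ and
$1/A_d(\lceil r/10\rceil)$.

Because the bounds are uniform in $d$, they identify the range of degrees in
which a sampling lower bound holds. Put $\alpha(N)=\min\{k\geq1:A_k(k)\geq N\}$.
For all sufficiently large $N$, the largest overlap of a degree-$d$ source with
$\Ber(1/3)^{\otimes N}$ is
\[
 \begin{cases}
  \text{at most }\exp(-N/\log^*N)&\text{if }d\leq\alpha(N),\\
  \text{at least }1-2^{-N}&\text{if }d\geq\alpha(N)+2
 \end{cases}
\]
(\Cref{cor:threshold}). At $d=\alpha(N)+1$, each alternative occurs for
infinitely many $N$. The samplers are already strong in small degree: degree six
achieves distance $2^{-N}$ whenever $N$ is at most a tower of $65536$ twos. The
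threshold is $\alpha(N)+O_p(1)$ when $1/3$ is replaced by any $p\in(0,1)$ that is
neither a dyadic rational nor a Liouville number (\Cref{cor:other-p}).

We also strengthen the passage from one coordinate to many. For every $d\geq1$,
\begin{equation}
 3\delta_d^4\leq c_d\leq\tfrac92\delta_d^2
 \label{eq:intro-amplification}
\end{equation}
(\Cref{cor:gap-exponent}). For quadratics this raises the exponent $2^{-26}$
of~\cite[Corollary~6]{Zhong26} to $2^{-17}$. We have not determined the correct
power of $\delta_d$ in Eqn.~\eqref{eq:intro-amplification}. Its value has no
effect on the form of Eqn.~\eqref{eq:intro-main} or on the threshold.

The main structural ingredient is a bias-versus-rank theorem over $\F_2$. If
$\deg g\leq d$ and $|\E(-1)^g|\geq2^{-k}$, then $g$ is a function of at most
$(2^{d+1}(k+3))^{d-1}$ of its own iterated derivatives (\Cref{thm:bias-rank}).

\subsection{Relation to Previous Results}

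\paragraph{Sampling lower bounds.}
The closest work is~\cite{Zhong26}. We take from it the reweighting of the seed
by the common mass of source and target, and the idea of testing coordinate means
on affine subspaces of the seed space. Our choice of subspace and its analysis are
different, and they account for the fourth power in place of the sixth. Byramji,
Kane, Morris, and Ostuni~\cite{BKMO26} construct other hard targets for polynomial
sources from robust extractors. The threshold here concerns product targets and
places no limit on that approach.

\paragraph{Bias and rank.}
Green and Tao~\cite{GT09} proved that a biased polynomial of degree below the
characteristic is a function of boundedly many polynomials of lower degree.
Kaufman and Lovett~\cite{KL08} removed the restriction on the characteristic.
Haramaty and Shpilka~\cite{HS10} obtained good bounds in degrees three and four.
For multilinear forms, Janzer~\cite{Janzer20} and
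Mili\'cevi\'c~\cite{Milicevic19} bounded partition rank by a polynomial in analytic
rank, and Chen and Ye~\cite{CY26} recently obtained a linear bound. These results
give finer structure than \Cref{thm:bias-rank}, but their transfer to polynomials
divides by $d!$ and is unavailable over $\F_2$. We know of no earlier bound over
$\F_2$ that is polynomial in $k$ for every degree. Our proof adapts the induction
by which Viola~\cite{Viola09}, building on Bogdanov and Viola~\cite{BV10}, showed
that sums of small-bias generators fool polynomials. The new point is that the
induction can control all translates of a polynomial simultaneously.

\paragraph{Regularization.}
Deducing a gap from a bias-versus-rank theorem by regularization
follows~\cite{GT09,Lovett09,KS26}. We arrange the argument so that each degree
costs exactly one level of the hierarchy, and we give a construction that gains
one level per degree. In a different setting, Moshkovitz and Shapira~\cite{MS19}
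showed that Ackermann-type bounds are necessary for hypergraph regularity.

\subsection{Proof Overview}

Suppose a source has overlap $e^{-L}$ with the target. Then some seed distribution
is within relative entropy $L$ of uniform, and its output is within relative
entropy $L$ of the target. We draw two independent seeds from it, condition on
their sum, and repeat. After $t$ rounds the distribution is invariant under a
subspace, and on every coset each coordinate mean is at least $\delta_d$ away from
$1/3$. Since the two seeds are independent, the correlation created in a round is
the squared norm of a mean vector, which is bounded \emph{linearly} by relative
entropy. With $K=2^t$ this gives $N\delta_d^2\leq N/(4K)+KL/4$, and hence
$L\geq3\delta_d^4N$.

To bound $\delta_d$ from below, we show that a random subspace of dimension
$O(2^dk)$ estimates the bias of a degree-$d$ polynomial $g$ to within $2^{-k}$ on
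\emph{every} coset. If $g$ is biased, then $g(x)$ can be recovered at every $x$ by
a majority vote over its derivatives along that subspace. Those derivatives lie in
a space of small dimension, which gives the rank bound. Now consider a function of
$r$ polynomials of degree $d$. Either they behave like fresh random bits, or one
of them can be exchanged for polynomials of lower degree. An exchange applies the
bound for degree $d-1$ once, and there are at most $r$ exchanges. This is the
recursion that defines $A_d$.

The construction runs the same recursion forward. A cubic can approximate any bias
of size at most $4^{-n}$ to within $4^{-2^n}$. One additional degree lets us add $n$
biases, at the price of a factor $2^{-n}$. Each summand corrects the error left by
the previous ones, so the precision available in one degree is iterated $n$ times
in the next.

\subsection{Organization of the Paper}

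\Cref{sec:prelim} fixes notation. \Cref{sec:amplification} relates the exponent to
the gap. \Cref{sec:gap-lower} proves the bias-versus-rank theorem and the lower
bounds on the gap, and \Cref{sec:gap-upper} gives the matching constructions.
\Cref{sec:threshold} combines these results. Apart from textbook facts about
entropy and the value of $\delta_2$, the proofs are self-contained.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Gaps and Exponents}

We identify a Boolean function with its multilinear polynomial over $\F_2$, and we
read its values as the reals $0$ and $1$ inside expectations. As in~\cite{KS26},
$\rank_d(q)\leq r$ means that $q$ is a function of at most $r$ polynomials of
degree at most $d$. For $r=1$ this says that $\deg q\leq d$. Restriction to an
affine subspace preserves the condition $\rank_d(q)\leq r$.

For $p\in(0,1)$, let $\delta_{d,r}(p)$ be the infimum of $|\E q-p|$ over all $q$
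with $\rank_d(q)\leq r$, in any number of variables. The constant functions show
that $\delta_{d,r}(p)\leq1/2$. Let $c_{d,r}(p)$ be the largest $c$ such that
\[
 \Ov\bigl(Q(\U_s),\Ber(p)^{\otimes n}\bigr)\leq e^{-cn}
\]
for all $s$, $n$, and $Q:\F_2^s\to\F_2^n$ with $\rank_d(Q_i)\leq r$ for every $i$.
We omit $r$ when $r=1$, and omit $p$ when $p=1/3$. It is known that
$\delta_2=1/24$, attained by $x_1x_2+x_3x_4$; see~\cite[Section~6.1]{KS26} or the
proof of~\cite[Corollary~6]{Zhong26}.

\subsection{Bias and Derivatives}

The \emph{bias} of $g:\F_2^s\to\F_2$ is the signed quantity
$\bias(g)=\E(-1)^g=1-2\E g$. The derivative $\partial_ag(x)=g(x+a)+g(x)$ has degree
at most $d-1$ if $g$ has degree at most $d\geq1$. Given directions
$h_1,\ldots,h_\ell$ and $S\subseteq[\ell]$, let $\partial_Sg$ be the iterated
derivative along the $h_j$ with $j\in S$. Translation by $v_jh_j$ is the operator
$1+v_j\partial_{h_j}$, so
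\begin{equation}
 g\Bigl(x+\sum_jv_jh_j\Bigr)=\sum_{S\subseteq[\ell]}\partial_Sg(x)\prod_{j\in S}v_j
 \qquad(v\in\F_2^\ell).
 \label{eq:taylor}
\end{equation}

\subsection{Relative Entropy}

Entropy $H$ and relative entropy $\KL$ are measured in nats. We use the following
standard facts~\cite{CT06}. Applying a map to both arguments does not increase
$\KL$. If $R\leq CM$ pointwise, then $\KL(R\Vert M)\leq\ln C$. If $R$ is a random
distribution with mean $\bar R$, and $M$ has full support, then
\begin{equation}
 \E\,\KL(R\Vert M)=\E\,\KL(R\Vert\bar R)+\KL(\bar R\Vert M).
 \label{eq:compensation}
\end{equation}
Finally, superadditivity against a product measure and Pinsker's inequality show
that every law $R$ on $\{0,1\}^n$ satisfies
\begin{equation}
 \sum_{i=1}^n\bigl(\E_{y\sim R}\,y_i-p\bigr)^2
 \leq\tfrac12\KL\bigl(R\Vert\Ber(p)^{\otimes n}\bigr).
 \label{eq:pinsker}
\end{equation}

\subsection{The Ackermann Hierarchy}

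We have $A_1(n)=2n$, $A_{k+1}(0)=1$, and $A_{k+1}(n+1)=A_k(A_{k+1}(n))$. The value
$A_k(n)$ is increasing in $n$ and nondecreasing in $k$. Moreover $A_k(1)=2$,
$A_k(2)=4$, and $A_{k+1}(3)=A_k(4)$. Monotonicity in $k$ gives
\begin{equation}
 A_k(n+1)\geq A_j(A_k(n))\qquad(j<k).
 \label{eq:ack-step}
\end{equation}
Thus raising the argument by one at least doubles $A_k$ when $k\geq2$, and at least
exponentiates it when $k\geq3$. Induction on $k$ now yields
\begin{equation}
 A_k(3)\geq2^{k+1}\qquad(k\geq2).
 \label{eq:ack-three}
\end{equation}
We put $\log^*N=\min\{n:A_3(n)\geq N\}$ and write $T^{(r)}$ for the $r$-fold
iterate of a function $T$.

\section{Fourth-Power Amplification for Product Distributions}
\label{sec:amplification}

\subsection{The Amplification Theorem}

The initial seed distribution below is the one used
in~\cite[Theorem~3]{Zhong26}. Conditioning two independent copies on their sum is
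a familiar entropic substitute for the Cauchy--Schwarz inequality; see, for
example,~\cite{Tao10}.

\begin{theorem}[Amplification with a fourth power]
\label{thm:amplification}
Let $p\in(0,1)$ and $0<\delta\leq1/2$. Suppose that the mean of every coordinate of
$Q:\F_2^s\to\F_2^n$ on every affine subspace differs from $p$ by at least
$\delta$. Then
\[
 \Ov\bigl(Q(\U_s),\Ber(p)^{\otimes n}\bigr)\leq\exp(-3\delta^4n).
\]
\end{theorem}

\begin{proof}
Write $P=Q(\U_s)$, $M=\Ber(p)^{\otimes n}$, and $\Ov(P,M)=e^{-L}$. Define a
probability distribution on seeds by
\[
 \nu(x)=e^L2^{-s}\min\{1,\,M(Q(x))/P(Q(x))\}.
\]
Then $\nu\leq e^L\U_s$ and $Q(\nu)=e^L\min\{P,M\}\leq e^LM$. Hence both
$\KL(\nu\Vert\U_s)$ and $\KL(Q(\nu)\Vert M)$ are at most $L$.

We define random subspaces $W_j$ and random distributions $\nu_j$, starting from
$W_0=\{0\}$ and $\nu_0=\nu$. Given $(W_j,\nu_j)$, draw $X$ and $X'$ independently
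from $\nu_j$ and put $h=X+X'$. Let $W_{j+1}$ be the span of $W_j$ and $h$, and let
$\nu_{j+1}$ be the conditional law of $X$ given $h$. Thus $\nu_{j+1}(x)$ is
proportional to $\nu_j(x)\nu_j(x+h)$. By induction, $\nu_j$ is invariant under
translation by $W_j$, and $\E\nu_j=\nu$.

Conditionally on the first $j$ rounds, the expected entropy of $\nu_{j+1}$ is
$H(X,X')-H(h)\geq2H(\nu_j)-s\ln2$. Therefore
$\E\,\KL(\nu_j\Vert\U_s)\leq2^j\KL(\nu\Vert\U_s)$, and
Eqn.~\eqref{eq:compensation} gives $\E\,\KL(\nu_j\Vert\nu)\leq(2^j-1)L$. Applying
the map $Q$ and using Eqn.~\eqref{eq:compensation} again, we get
$\E\,\KL(Q(\nu_j)\Vert M)\leq2^jL$. By Eqn.~\eqref{eq:pinsker}, the vector
$m_j=\E_{x\sim\nu_j}Q(x)-p\mathbf1\in\mathbb R^n$ satisfies
\begin{equation}
 \E\|m_j\|_2^2\leq2^{j-1}L.
 \label{eq:mean-vector}
\end{equation}

Now put
\[
 \phi_j(x)=\E_{w\in W_j}Q(x+w)-p\mathbf1,\qquad
 u_j=\E\,\E_{x\sim\nu_j}\|\phi_j(x)\|_2^2.
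\]
The hypothesis gives $u_j\geq n\delta^2$ for every $j$. Invariance of $\nu_j$ gives
$\E_{x\sim\nu_j}\phi_j(x)=m_j$. In round $j+1$ we have
$\phi_{j+1}(X)=\frac12(\phi_j(X)+\phi_j(X'))$, also when $h\in W_j$. Given the first
$j$ rounds, $X$ and $X'$ are independent, so
\[
 u_{j+1}=\tfrac12u_j+\tfrac12\E\|m_j\|_2^2.
\]
A bit has variance at most $1/4$, so $u_0\leq n/4+L/2$. With
Eqn.~\eqref{eq:mean-vector}, this gives $u_1\leq n/8+L/2$, and then by induction
\[
 n\delta^2\leq u_t\leq\frac n{4K}+\frac{KL}4\qquad(K=2^t,\ t\geq1).
\]
Choose $K$ so that $y=1/(K\delta^2)$ lies in $(1,2]$. Then $K\geq2$, because
$\delta\leq1/2$. Rearranging gives $L\geq(4y-y^2)\delta^4n\geq3\delta^4n$.
\end{proof}

\subsection{The Exponent in Terms of the Gap}

\begin{corollary}[Two-sided comparison]
\label{cor:gap-exponent}
For all $d,r\geq1$ and $p\in(0,1)$,
\[
 3\delta_{d,r}(p)^4\leq c_{d,r}(p)\leq\frac{\delta_{d,r}(p)^2}{p(1-p)}.
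\]
In particular, $c_2\geq3/24^4>2^{-17}$.
\end{corollary}

\begin{proof}
Rank does not increase under affine restriction, so the lower bound follows from
\Cref{thm:amplification}. For the upper bound, the Cauchy--Schwarz and Jensen
inequalities give, for any laws $P$ and $M$,
\[
 2\Ov(P,M)\geq\Bigl(\sum_y\sqrt{P(y)M(y)}\Bigr)^2\geq e^{-\KL(P\Vert M)}.
\]
Evaluate a function $q$ with $\rank_d(q)\leq r$ and mean $a$ on $n$ disjoint seeds.
Since $\KL(\Ber(a)\Vert\Ber(p))\leq(a-p)^2/(p(1-p))$, the resulting source has
overlap at least $\frac12\exp(-n(a-p)^2/(p(1-p)))$ with $\Ber(p)^{\otimes n}$. Let
$n\to\infty$ and take the infimum over $q$.
\end{proof}

\section{Lower Bounds on the Gap}
\label{sec:gap-lower}

\subsection{Estimating the Bias on Every Coset}

For $g:\F_2^s\to\F_2$ and a subspace $W\subseteq\F_2^s$, define
\[
 \err(g,W)=\max_x\bigl|\E_{w\in W}(-1)^{g(x+w)}-\bias(g)\bigr|.
\]
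Enlarging $W$ cannot increase this quantity. The two estimates in the next proof
correspond to the two cases of Viola's argument~\cite{Viola09}. What matters here
is that their right sides do not depend on $x$.

\begin{lemma}[A random subspace is accurate on all cosets]
\label{lem:cosets}
Let $d\geq0$ and $k\geq1$ be integers, and let $\deg g\leq d$. If $W$ is spanned by
$t\geq(2^{d+1}-2)k$ independent uniform vectors, then $\E\err(g,W)\leq2^{2-k}$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. We may take
$t=(2^{d+1}-2)k$. Write $W=W'+Z$, where $W'$ is spanned by the first
$(2^d-2)\cdot2k$ vectors and $Z$ by the remaining vectors $z_1,\ldots,z_{2k}$. Put
$e(a)=\err(\partial_ag,W')$. By induction, $\E_{W'}e(a)\leq2^{2-2k}$ for every fixed
$a$.

Let $b=\bias(g)$ and $\beta(x)=\E_{w\in W}(-1)^{g(x+w)}$. For every $y$ we have
$b\,(-1)^{g(y)}=\E_{a\in\F_2^s}(-1)^{\partial_ag(y)}$. Averaging over all $y$ gives
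$b^2=\E_a\bias(\partial_ag)$. Averaging over $y\in x+W$, which is a union of cosets
of $W'$, therefore gives
\begin{equation}
 |b\,\beta(x)-b^2|\leq\E_{a\in\F_2^s}e(a).
 \label{eq:coset-linear}
\end{equation}
Next, by Cauchy--Schwarz,
\begin{align}
 \beta(x)^2&\leq\E_{w\in W'}\bigl(\E_{z\in Z}(-1)^{g(x+w+z)}\bigr)^2\notag\\
 &=\E_{z,a\in Z}\,\E_{w\in W'}(-1)^{\partial_ag(x+z+w)}
 \leq\E_{a\in Z}\bigl[\bias(\partial_ag)+e(a)\bigr].
 \label{eq:coset-square}
\end{align}
Since $(\beta-b)^2=(\beta^2-b^2)-2(b\beta-b^2)$, Eqns.~\eqref{eq:coset-linear}
and~\eqref{eq:coset-square} imply
\[
 \err(g,W)^2\leq\E_{a\in Z}\bigl[\bias(\partial_ag)-b^2+e(a)\bigr]
 +2\E_{a\in\F_2^s}e(a).
\]
A uniform element of $Z$ is $a=\sum_iv_iz_i$ with $v$ uniform in $\F_2^{2k}$. For
$v=0$, the bracket is at most $1$. For each $v\neq0$, the vector $a$ is uniform in
$\F_2^s$ and independent of $W'$, so the bracket has expectation at most
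$2^{2-2k}$. Hence
\[
 \E\err(g,W)^2\leq2^{-2k}+3\cdot2^{2-2k}\leq(2^{2-k})^2,
\]
and the claim follows by Jensen's inequality.
\end{proof}

\subsection{Bias and Rank in Characteristic Two}

\begin{theorem}[A polylogarithmic rank bound]
\label{thm:bias-rank}
Let $d\geq2$ and $k\geq1$ be integers, and put $t=2^{d+1}(k+3)$. Suppose that
$\deg g\leq d$ and $|\bias(g)|\geq2^{-k}$. Then there is a subspace $W$ of
dimension at most $t$ such that, for every basis of $W$, the polynomial $g$ is a
function of the derivatives $\partial_Sg$ with $1\leq|S|\leq d-1$. In particular,
\[
 \rank_{d-1}(g)\leq t^{d-1}.
\]
\end{theorem}

\begin{proof}
By \Cref{lem:cosets} with $k+3$ in place of $k$, some $W$ of dimension at most $t$
has $\err(g,W)\leq2^{-k-1}$. For every $x$, the average
$\beta(x)=\E_{w\in W}(-1)^{g(x+w)}$ is then nonzero and has the sign of $\bias(g)$.
Since
\[
 \E_{w\in W}(-1)^{\partial_wg(x)}=(-1)^{g(x)}\beta(x),
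\]
the values $\partial_wg(x)$ for $w\in W$ determine $g(x)$. By
Eqn.~\eqref{eq:taylor}, these values are determined by the $\partial_Sg(x)$ with
$S\neq\emptyset$. The derivatives with $|S|\geq d$ are constant. There are at most
$t^{d-1}$ remaining sets $S$, and each $\partial_Sg$ has degree at most $d-|S|$.
\end{proof}

When the bias is near $1/3$, almost all of these derivatives can be replaced by
polynomials of still lower degree. This is what produces a constant argument in
Eqn.~\eqref{eq:intro-main}.

\begin{corollary}[Three polynomials of top degree suffice]
\label{cor:three}
Let $d\geq3$, $\deg g\leq d$, and $|\bias(g)|\geq3/10$. Then $g$ is a function of at
most $2^{2d^2}$ polynomials of degree at most $d-1$, of which at most three have
degree exactly $d-1$.
\end{corollary}

\begin{proof}
Take $W$ and $\beta$ from the preceding proof with $k=2$, so that $t=10\cdot2^d$.
We have
\[
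 \E_{a\in W}\bias(\partial_ag)=\E_x\beta(x)^2\geq\bias(g)^2\geq0.09.
\]
Call $a\in W$ \emph{good} if $\bias(\partial_ag)\geq2^{-6}$. The good vectors have
density at least $0.09-2^{-6}>1/16$ in $W$, so their span has codimension at most
three. Choose a basis of $W$ in which all but at most three vectors are good.

For a good basis vector $a$, \Cref{thm:bias-rank} expresses $\partial_ag$ as a
function of at most $(9\cdot2^d)^{d-2}\leq t^{d-2}$ polynomials of degree at most
$d-2$. The derivatives $\partial_Sg$ with $|S|\geq2$ already have degree at most
$d-2$. In total we use at most $2t^{d-1}\leq2^{(d+4)(d-1)+1}\leq2^{2d^2}$
polynomials.
\end{proof}

\subsection{One Level of the Hierarchy per Degree}

\begin{lemma}[Removing the top degree]
\label{lem:regularize}
Fix $p\in(0,1)$ and $d\geq2$. Let $B$ be a nondecreasing integer-valued function
with $B(m)\geq m$ and $\delta_{d-1,m}(p)\geq2^{-B(m)}$ for all $m\geq1$. Put
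\[
 T(m)=\bigl(2^{d+4}B(m)\bigr)^{d-1}.
\]
Suppose that $q$ is a function of at most $m$ polynomials of degree at most $d$, of
which at most $r$ have degree exactly $d$. Then $|\E q-p|\geq2^{-T^{(r+1)}(m)}$.
\end{lemma}

\begin{proof}
We use induction on $r$. Note that $T$ is nondecreasing and $T(m)\geq B(m)+1>m$.
After padding with zero polynomials, write
$q=\Gamma(f_1,\ldots,f_\ell,g_1,\ldots,g_{m-\ell})$, where $\ell\leq r$,
$\deg f_i=d$, and $\deg g_j<d$. For $a\in\F_2^\ell$ and $c\in\F_2^{m-\ell}$, put
$F_{a,c}=\sum_ia_if_i+\sum_jc_jg_j$. Abbreviate $B=B(m)$.

Suppose first that $|\bias(F_{a,c})|<2^{-2B}$ whenever $a\neq0$. This holds
vacuously if $r=0$. Let $q^*$ be obtained from $q$ by replacing the $f_i$ with fresh
variables. Then $\rank_{d-1}(q^*)\leq m$, so $|\E q^*-p|\geq2^{-B}$. Let
$\gamma(a,c)$ be the Fourier coefficients of $\Gamma-\frac12$. Parseval's identity
and Cauchy--Schwarz give $\sum|\gamma(a,c)|\leq2^{m/2-1}$. The terms with $a=0$
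contribute equally to $\E q$ and $\E q^*$, and the other terms contribute nothing to
$\E q^*$. Thus
\[
 |\E q-\E q^*|=\Bigl|\sum_{a\neq0}\sum_c\gamma(a,c)\bias(F_{a,c})\Bigr|
 \leq2^{m/2-1-2B}\leq2^{-B-1}.
\]
It follows that $|\E q-p|\geq2^{-B-1}\geq2^{-T^{(r+1)}(m)}$.

Otherwise, $|\bias(F_{a,c})|\geq2^{-2B}$ for some pair with $a_i=1$ for some $i$. By
\Cref{thm:bias-rank}, $F_{a,c}$ is a function of at most $(2^{d+1}(2B+3))^{d-1}$
polynomials of degree less than $d$. These polynomials, together with the other
members of the list, determine $f_i$. So we may add them to the list and delete
$f_i$. The new list has at most $r-1$ members of degree $d$, and its length is at
most
\[
 m+\bigl(2^{d+1}(2B+3)\bigr)^{d-1}\leq\bigl(2^{d+1}\cdot6B\bigr)^{d-1}\leq T(m).
\]
By induction, $|\E q-p|\geq2^{-T^{(r)}(T(m))}$.
\end{proof}

For an integer $\kappa\geq24$, call $p$ \emph{$\kappa$-Diophantine} if
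$|p-a/2^m|\geq2^{-\kappa m}$ for all integers $a$ and $m\geq1$. The number $1/3$ is
$24$-Diophantine. Every real that is neither a dyadic rational nor a Liouville
number is $\kappa$-Diophantine for some $\kappa$.

\begin{theorem}[Lower bounds on the gap]
\label{thm:gap-lower}
If $p\in(0,1)$ is $\kappa$-Diophantine, then for all $d,r\geq1$,
\begin{equation}
 \delta_{d,r}(p)\geq2^{-A_d(\kappa r)}.
 \label{eq:gap-rank-lower}
\end{equation}
For $p=1/3$ and every $d\geq4$, we have $\delta_d\geq2^{-A_{d-1}(17)}$.
\end{theorem}

\begin{proof}
A function of $r$ affine forms has mean in $2^{-r}\mathbb Z$, so
$\delta_{1,r}(p)\geq2^{-\kappa r}$. This proves Eqn.~\eqref{eq:gap-rank-lower} for
$d=1$. For $d=2$, apply \Cref{lem:regularize} with $B(m)=\kappa m$. Then
$T(m)=64\kappa m$, and since $\kappa\geq24$,
\[
 T^{(r+1)}(r)=(64\kappa)^{r+1}r\leq(64\kappa)^{2r}\leq2^{\kappa r}=A_2(\kappa r).
\]

Let $d\geq3$. By induction, \Cref{lem:regularize} applies with
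$B(m)=A_{d-1}(\kappa m)$. Write $T_d$ for the resulting function $T$. We claim that
\begin{equation}
 T_d(A_d(j))\leq A_d(j+3)\qquad\text{whenever }A_d(j)\geq\kappa.
 \label{eq:three-steps}
\end{equation}
Put $m=A_d(j)$ and $y=A_{d-1}(\kappa m)$. Since $\kappa m\leq m^2\leq2^m\leq
A_{d-1}(m)$, we have $y\leq A_d(j+2)$. Eqns.~\eqref{eq:ack-step}
and~\eqref{eq:ack-three} give $y\geq A_{d-1}(7)\geq2^{d+4}\geq2^7$. Therefore
\[
 T_d(m)\leq y^{2(d-1)}\leq2^{2(\log_2y)^2}\leq2^y\leq A_{d-1}(y)\leq A_d(j+3),
\]
as claimed. Now take $j=r+\lceil\log_2\kappa\rceil$, so that
$A_d(j)\geq2^j\geq\max\{r,\kappa\}$. Iterating Eqn.~\eqref{eq:three-steps} gives
\[
 T_d^{(r+1)}(r)\leq A_d\bigl(4r+3+\lceil\log_2\kappa\rceil\bigr)\leq A_d(\kappa r),
\]
which proves Eqn.~\eqref{eq:gap-rank-lower}.

For the last assertion, let $\kappa=24$, $d\geq4$, and $\deg q\leq d$. We may assume
that $|\E q-1/3|<1/60$, and then $\bias(q)>3/10$. By Eqns.~\eqref{eq:ack-step}
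and~\eqref{eq:ack-three}, $A_{d-1}(4)\geq2^{2^d}\geq2d^2$ and hence
$A_{d-1}(5)\geq2^{2d^2}$. So \Cref{cor:three} lets us apply \Cref{lem:regularize} in
degree $d-1$ with $r=3$ and $m=A_{d-1}(5)$. Four applications of
Eqn.~\eqref{eq:three-steps} in degree $d-1$ give $T_{d-1}^{(4)}(m)\leq A_{d-1}(17)$.
\end{proof}

\section{Polynomials with Prescribed Bias}
\label{sec:gap-upper}

Let $\cB_d$ be the set of biases of polynomials of degree at most $d$. We say that
$\theta$ is \emph{within $\varepsilon$ of $\cB_d$} if $|\theta-b|\leq\varepsilon$ for
some $b\in\cB_d$. Adding polynomials on disjoint variables shows that $\cB_d$ is
closed under products. The functions of $d$ variables show that every
$\theta\in[-1,1]$ is within $2^{-d}$ of $\cB_d$. We impose equations by the standard
device of multipliers: if $w_1,\ldots,w_\ell$ are fresh variables, then
\begin{equation}
 \bias\Bigl(\Lambda+\sum_iw_iC_i\Bigr)
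 =\E\bigl[(-1)^\Lambda\,\mathbf1_{C_1=\cdots=C_\ell=0}\bigr].
 \label{eq:multipliers}
\end{equation}

\subsection{Approximating Small Biases}

The first construction uses $2n$ selector bits to address about $2^{n+1}$ binary
digits. The equations needed to look up a digit are switched on only to the extent
that the weight of that digit can pay for them.

\begin{lemma}[Cubics give exponential precision]
\label{lem:cubic}
For every $n\geq1$, every real $\theta$ with $|\theta|\leq4^{-n}$ is within
$4^{-2^n}$ of $\cB_3$.
\end{lemma}

\begin{proof}
Take variables $a_i$ and $y_i$ for $i\in[n]$, variables $z_S$ for nonempty
$S\subseteq[n]$, and variables $x_{i,u}$ for $i\in[n]$ and $u\in[2^{i-1}]$. Set
$a_0=1$, $a_{n+1}=0$, and $z_\emptyset=1$. Consider the equations, each of degree at
most two,
\begin{align}
 a_i(1+a_{i-1})=0,\quad y_i(1+a_i)&=0 &&(i\in[n]),\label{eq:sel}\\
 a_iz_S+y_iz_{S\setminus\{i\}}&=0 &&(S\neq\emptyset,\ i=\max S),\label{eq:mon}\\
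 y_ix_{i,u}&=0 &&(i\in[n],\ u\in[2^{i-1}]).\label{eq:pad}
\end{align}
Eqn.~\eqref{eq:sel} holds exactly when, for some $0\leq\ell\leq n$, we have
$a=1^\ell0^{n-\ell}$ and $y_i=0$ for all $i>\ell$. Fix such a pair $(a,y)$. The
instances of Eqn.~\eqref{eq:mon} with $\max S>\ell$ are then vacuous. The others
hold exactly when $z_S=\prod_{i\in S}y_i$ for each of the $2^\ell-1$ nonempty sets
$S\subseteq[\ell]$. Eqn.~\eqref{eq:pad} fixes another $\sum_iy_i2^{i-1}$ variables.
So, given $(a,y)$, all the equations hold with probability $2^{-j(\ell,y)}$, where
\[
 j(\ell,y)=2^\ell-1+\sum_{i\leq\ell}y_i2^{i-1}.
\]
As $(a,y)$ ranges over the solutions of Eqn.~\eqref{eq:sel}, $j(\ell,y)$ takes each
value from $0$ to $J=2^{n+1}-2$ exactly once.

Let $\sigma_0,\ldots,\sigma_J\in\F_2$ be arbitrary. For each $\ell$, expand
$(y_1,\ldots,y_\ell)\mapsto\sigma_{j(\ell,y)}$ as a multilinear polynomial, and
replace each monomial $\prod_{i\in S}y_i$ by $z_S$. This gives an affine form
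$\Lambda_\ell(z)$. The quadratic
$\Lambda=\sum_{\ell=0}^n(a_\ell+a_{\ell+1})\Lambda_\ell(z)$ equals
$\sigma_{j(\ell,y)}$ on every solution of the system. By
Eqn.~\eqref{eq:multipliers},
\[
 4^{-n}\sum_{j=0}^J(-1)^{\sigma_j}2^{-j}\in\cB_3.
\]
The signed sums run through all odd multiples of $2^{-J}$ in $(-2,2)$. Hence $\theta$
is within $4^{-n}2^{-J}\leq4^{-2^n}$ of $\cB_3$.
\end{proof}

\begin{lemma}[Each degree iterates the previous one]
\label{lem:small}
Let $d\geq3$ and $n\geq1$.
\begin{enumerate}
\item[(a)] Every $\theta$ with $|\theta|\leq4^{-n}$ is within $4^{-A_{d-1}(n)}$ of
$\cB_d$.
\item[(b)] For every $\theta$ with $|\theta|\leq1/4$, there are
$b_1,\ldots,b_n\in\cB_d$ with $|\theta-\sum_ib_i|\leq4^{-A_d(n)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) for $d=3$ is \Cref{lem:cubic}. Assume (a) in degree $d$ for all $n$. To
prove (b), note that $|\theta|\leq4^{-A_d(0)}$. If the remainder after $i$ summands
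has absolute value at most $4^{-A_d(i)}$, then (a) supplies a further summand that
reduces it to at most $4^{-A_{d-1}(A_d(i))}=4^{-A_d(i+1)}$.

We now deduce (a) in degree $d+1$. For $n=1$ it follows from \Cref{lem:cubic},
because $A_d(1)=2$. Let $n\geq2$. Then $|2^n\theta|\leq1/4$, so (b) gives
polynomials $q_1(x),\ldots,q_n(x)$ of degree at most $d$ whose biases $b_i$ satisfy
$|2^n\theta-\sum_ib_i|\leq4^{-A_d(n)}$. Take fresh variables $y_1,\ldots,y_n$. The
equations $y_iy_j=0$ for $i<j$ and $1+\sum_iy_i=0$ hold exactly when $y$ is a unit
vector. Apply Eqn.~\eqref{eq:multipliers} to these equations with
$\Lambda=\sum_iy_iq_i(x)$. The result has degree at most $d+1$ and bias
$2^{-n}\sum_ib_i$, which is within $4^{-A_d(n)}$ of $\theta$.
\end{proof}

\subsection{Approximating a Fixed Probability}

\begin{theorem}[Upper bounds on the gap]
\label{thm:gap-upper}
The following bounds hold, and each is witnessed by a single function.
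\begin{enumerate}
\item[(a)] If $j,n\geq1$, $|1-2p|\leq1-2^{-j}$, and $d\geq2j+2n$, then
$\delta_d(p)\leq4^{-A_{d-j-1}(n)}$.
\item[(b)] If $d\geq5$, then $\delta_d\leq4^{-A_{d-1}(3)}$. If $d\geq11$, then
$\delta_d\leq4^{-A_{d-2}(d)}$.
\item[(c)] If $d\geq3$ and $r\geq1$, then
$\delta_{d,r}\leq4^{-A_d(\lceil r/10\rceil)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
It suffices to approximate the bias $\theta=1-2p$ to the stated accuracy. For
$p=1/3$ we have $\theta=1/3$. We first record a way to refine a coarse
approximation. If $d\geq j+3$ and $b_0\in\cB_{d-j}$, then
\begin{equation}
 \bigl|\theta-(1-2^{-j})b_0\bigr|\leq2^{-j}4^{-n}
 \quad\Longrightarrow\quad
 \theta\text{ is within }4^{-A_{d-j-1}(n)}\text{ of }\cB_d.
 \label{eq:refine}
\end{equation}
Indeed, \Cref{lem:small}(a) gives $b_1\in\cB_{d-j}$ within $4^{-A_{d-j-1}(n)}$ of
$2^j(\theta-(1-2^{-j})b_0)$. Let $q_0$ and $q_1$ have degree at most $d-j$ and biases
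$b_0$ and $b_1$, and let $Y$ be a product of $j$ fresh variables. Then
$(1+Y)q_0+Yq_1$ has degree at most $d$ and bias $(1-2^{-j})b_0+2^{-j}b_1$.

For (a), choose $b_0\in\cB_{d-j}$ within $2^{-(d-j)}\leq2^{-j}4^{-n}$ of
$\theta/(1-2^{-j})$, and apply Eqn.~\eqref{eq:refine}.

For (b), a product of four variables has bias $7/8$, so $b_0=(7/8)^3$ lies in
$\cB_4$. We have $|1/3-b_0/2|=5/3072\leq2^{-1}4^{-4}$. For $d\geq5$,
Eqn.~\eqref{eq:refine} with $j=1$ and $n=4$ gives accuracy
$4^{-A_{d-2}(4)}=4^{-A_{d-1}(3)}$. For $d\geq11$, first apply the argument for (a) to
$\theta=2/3$ in degree $d-1$, with $j=2$ and $n=3$. It gives $b_0\in\cB_{d-1}$ with
$|2/3-b_0|\leq4^{-A_{d-4}(3)}\leq4^{-d}$, where we used Eqn.~\eqref{eq:ack-three}.
Then apply Eqn.~\eqref{eq:refine} to $\theta=1/3$ with $j=1$ and $n=d$.

For (c), the case $r\leq4$ follows from $\delta_2=1/24<4^{-2}$. Otherwise choose
$R=2^{j-1}$ with $j\geq1$ and $r/10<R\leq r/5$. Let $q_0$ be a function of $j+2$
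variables whose bias $b_0$ satisfies $|2/3-b_0|\leq2^{-j-2}$. Then
$|R(2/3-b_0)|\leq1/8$. By \Cref{lem:small}(b), there are polynomials
$q_1,\ldots,q_R$ of degree at most $d$ whose biases sum to within $4^{-A_d(R)}$ of
$R(2/3-b_0)$. Use $j$ fresh bits as an address. On $R$ of the $2R$ addresses output
$q_0$, and on the others output $q_1,\ldots,q_R$, respectively. The bias of this
function is within $4^{-A_d(R)}$ of $1/3$, and its $\rank_d$ is at most
$2j+2+R\leq5R\leq r$. Finally, $R\geq\lceil r/10\rceil$.
\end{proof}

\section{The Optimal Exponent and the Degree Threshold}
\label{sec:threshold}

\subsection{The One-Third Product Distribution}

\begin{theorem}[The optimal exponent]
\label{thm:main}
For every $d\geq4$,
\[
 \frac1{A_{d-1}(19)}\leq c_d\leq\frac1{A_{d-1}(3)}.
\]
For every $d\geq3$ and $r\geq1$,
\[
 \frac1{A_d(26r)}\leq c_{d,r}\leq\frac1{A_d(\lceil r/10\rceil)}.
\]
\end{theorem}

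\begin{proof}
For $k\geq3$ and $n\geq2$, Eqn.~\eqref{eq:ack-step} gives
$A_k(n+1)\geq2^{A_k(n)}\geq4A_k(n)$, and hence
\begin{equation}
 2^{-4A_k(n)}\geq1/A_k(n+2).
 \label{eq:absorb}
\end{equation}
Both lower bounds now follow from \Cref{cor:gap-exponent} and \Cref{thm:gap-lower}
with $\kappa=24$.

For the upper bounds, \Cref{cor:gap-exponent} shows that a gap of at most $4^{-a}$,
with $a\geq1$, gives an exponent of at most $\frac92\,16^{-a}\leq1/a$. Apply parts
(b) and (c) of \Cref{thm:gap-upper}. In the remaining case $d=4$ of the first
assertion, we have $c_4\leq\frac92\delta_2^2=1/128<1/A_3(3)$.
\end{proof}

\subsection{Growing Degrees}

\begin{corollary}[The inverse-Ackermann threshold]
\label{cor:threshold}
Suppose that $\alpha(N)\geq21$.
\begin{enumerate}
\item[(a)] Every source of degree at most $\alpha(N)$ has overlap at most
$\exp(-N/\log^*N)$ with $\Ber(1/3)^{\otimes N}$.
\item[(b)] Some source of degree at most $\alpha(N)+2$ is within statistical distance
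$2^{-N}$ of $\Ber(1/3)^{\otimes N}$.
\end{enumerate}
In degree $\alpha(N)+1$, the conclusion of (a) holds for infinitely many $N$, and so
does the conclusion of (b).
\end{corollary}

\begin{proof}
We prove two statements for $d\geq21$. First, suppose that $N\geq A_{d-1}(20)$. By
Eqn.~\eqref{eq:ack-step}, $N\geq A_3(A_{d-1}(19))$, so $\log^*N\geq A_{d-1}(19)$.
\Cref{thm:main} then gives the conclusion of (a) in degree $d$. Second, suppose that
$N\leq A_{d-2}(d)$. \Cref{thm:gap-upper}(b) gives a polynomial of degree at most $d$
whose mean is within $4^{-N}$ of $1/3$. Evaluating it on $N$ disjoint seeds gives
statistical distance at most $N4^{-N}\leq2^{-N}$.

Put $k=\alpha(N)$, so that $A_{k-1}(k-1)<N\leq A_k(k)$. The first statement applies
with $d=k$, and the second with $d=k+2$. For $d=k+1$, the first applies when
$N=A_k(k)$, and the second when $N=A_{k-1}(k-1)+1$.
\end{proof}

In the same way, the first bound of \Cref{thm:gap-upper}(b) gives distance $2^{-N}$ in
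degree six for all $N\leq A_5(3)=A_3(65536)$.

\subsection{Other Bernoulli Parameters}

\begin{corollary}[The threshold for general $p$]
\label{cor:other-p}
For every $p\in(0,1)$, some source of degree $\alpha(N)+O_p(1)$ is within statistical
distance $2^{-N}$ of $\Ber(p)^{\otimes N}$. If $p$ is $\kappa$-Diophantine and
$\alpha(N)\geq\kappa+4$, then every source of degree less than $\alpha(N)$ has overlap
at most $\exp(-N/\log^*N)$ with $\Ber(p)^{\otimes N}$.
\end{corollary}

\begin{proof}
Put $k=\alpha(N)$, and choose $j\geq1$ with $|1-2p|\leq1-2^{-j}$. Apply
\Cref{thm:gap-upper}(a) with $n=4$ and $d=\max\{k+j+2,\,2j+8\}$. Since
\[
 A_{d-j-1}(4)\geq A_{k+1}(4)=A_k(A_{k+1}(3))\geq A_k(k)\geq N,
\]
we obtain a polynomial whose mean is within $4^{-N}$ of $p$. Independent copies give
the sampler.

For the lower bound, put $d=k-1\geq\kappa+3$. \Cref{cor:gap-exponent},
\Cref{thm:gap-lower}, and Eqn.~\eqref{eq:absorb} give $c_d(p)\geq1/A_d(\kappa+2)$.
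Moreover, $A_3(A_d(\kappa+2))\leq A_d(\kappa+3)\leq A_d(d)<N$, so
$c_d(p)\geq1/\log^*N$.
\end{proof}

The lower bound needs some arithmetic hypothesis on $p$ beyond being non-dyadic. If
$p$ lies within $4^{-N}$ of a multiple of $2^{-m}$, then degree $m$ already achieves
distance $2^{-N}$, however large $\alpha(N)$ is.

\begin{thebibliography}{BKMO26}

\bibitem[BKMO26]{BKMO26}
F.~Byramji, D.~M. Kane, J.~Morris, and A.~Ostuni.
Hard-to-sample distributions from robust extractors.
In \emph{RANDOM}, 2026. arXiv:2604.26179.

\bibitem[BV10]{BV10}
A.~Bogdanov and E.~Viola.
Pseudorandom bits for polynomials.
\emph{SIAM Journal on Computing}, 39(6), 2010.

\bibitem[CT06]{CT06}
T.~M. Cover and J.~A. Thomas.
\emph{Elements of Information Theory}. Wiley, second edition, 2006.

\bibitem[CY26]{CY26}
Q.~Chen and K.~Ye.
Partition rank and analytic rank over finite field.
arXiv:2611.30721, 2026.

\bibitem[GT09]{GT09}
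B.~Green and T.~Tao.
The distribution of polynomials over finite fields, with applications to the Gowers
norms. \emph{Contributions to Discrete Mathematics}, 4(2), 2009.

\bibitem[HS10]{HS10}
E.~Haramaty and A.~Shpilka.
On the structure of cubic and quartic polynomials. In \emph{STOC}, 2010.

\bibitem[Jan20]{Janzer20}
O.~Janzer.
Polynomial bound for the partition rank vs the analytic rank of tensors.
\emph{Discrete Analysis}, 2020:7.

\bibitem[KL08]{KL08}
T.~Kaufman and S.~Lovett.
Worst case to average case reductions for polynomials. In \emph{FOCS}, 2008.

\bibitem[KOW24]{KOW24}
D.~M. Kane, A.~Ostuni, and K.~Wu.
Locality bounds for sampling Hamming slices. In \emph{STOC}, 2024.

\bibitem[KS26]{KS26}
M.~M. Khodabandeh and I.~Shinkar.
On sampling lower bounds for polynomials.
In \emph{FOCS}, 2026. arXiv:2605.00995.

\bibitem[Lov09]{Lovett09}
S.~Lovett.
The density of weights of generalized Reed--Muller codes.
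arXiv:0904.0811, 2009.

\bibitem[Mil19]{Milicevic19}
L.~Mili\'cevi\'c.
Polynomial bound for partition rank in terms of analytic rank.
\emph{Geometric and Functional Analysis}, 29, 2019.

\bibitem[MS19]{MS19}
G.~Moshkovitz and A.~Shapira.
A tight bound for hypergraph regularity.
\emph{Geometric and Functional Analysis}, 29, 2019.

\bibitem[Tao10]{Tao10}
T.~Tao.
Sumset and inverse sumset theory for Shannon entropy.
\emph{Combinatorics, Probability and Computing}, 19(4), 2010.

\bibitem[Vio09]{Viola09}
E.~Viola.
The sum of $d$ small-bias generators fools polynomials of degree $d$.
\emph{Computational Complexity}, 18(2), 2009.

\bibitem[Vio12]{Viola12}
E.~Viola.
The complexity of distributions.
\emph{SIAM Journal on Computing}, 41(1), 2012.

\bibitem[Zho26]{Zhong26}
Y.~Zhong.
Exponential sampling lower bounds for polynomial sources.
arXiv:2609.06371, 2026.

\end{thebibliography}
\end{document}
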